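\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{A converse to \.Zuk's criterion and property (T)\\ for sparse random complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that \.Zuk's criterion locates the exact edge degree at which property (T)
becomes possible for 2--complexes with links of large girth. If a group acts properly and
cocompactly on such a complex, simply connected and with at most $14$ triangles at each
edge, then the group has the Haagerup property. With $15$ triangles at each edge there are
infinite Kazhdan groups for every girth. We deduce that the fundamental group of a union of
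$d$ random Steiner triple systems has property (T) with high probability if $d\geq15$, and
fails to have it with high probability if $d\leq14$. We also show that a bounded number of
determinantal 2--trees is enough to produce property (T).
\end{abstract}

\section{Introduction}

Thirty years ago, \.Zuk \cite{Zuk1} and Ballmann and \'Swi\k{a}tkowski \cite{BS}, building on
Garland \cite{Gar}, showed how to read Kazhdan's property (T) off the links of a
2--dimensional complex. It is enough that the random walk on each vertex link has second
eigenvalue below $1/2$. This criterion is the standard route to property (T) in random
topology. Hoffman, Kahle and Paquette \cite{HKP} applied it to the Linial--Meshulam complex,
and Vander Werf \cite{VW} applied it to unions of $\lceil\delta\log n\rceil$ determinantal
hypertrees. In both cases the edge degrees tend to infinity. We ask how sparse a complex can
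be and still have property (T), and what happens when it is too sparse for the criterion.

The \emph{degree} of an edge is the number of triangles containing it. If all degrees equal
$d$ and the links have large girth, then by the Alon--Boppana bound the second eigenvalue of
a link is at least about $2\sqrt{d-1}/d$. So the criterion can apply only when
$d>8+4\sqrt3\approx14.93$. Our main result says that this limitation belongs to the groups
and not just to the method. Recall that a group has the \emph{Haagerup property} if it has a
proper affine isometric action on a Hilbert space. No infinite subgroup of such a group has
property (T).

\begin{theorem}\label{main}
There is an absolute constant $g_0$ with the following property. Let $\Gamma$ act properly
and cocompactly on a simply connected pure 2--dimensional simplicial complex whose edges have
degree at most $14$ and whose links have girth at least $g_0$. Then $\Gamma$ has the Haagerup
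property.

On the other hand, for every $g$ there is an infinite group with property (T) acting freely
and cocompactly on a simply connected 2--complex whose edges have degree $15$ and whose links
have girth at least $g$.
\end{theorem}

For the applications we need to allow occasional edges of larger degree. Call an edge
\emph{heavy} if its degree exceeds $14$. The first half of Theorem \ref{main} is the case
$D=14$, $s=0$ of the following.

\begin{theorem}\label{robust}
For all $D$ and $s$ there is a $g$ such that the following holds. Let $\Gamma$ act properly
and cocompactly on a simply connected pure 2--dimensional simplicial complex $X$. Suppose that
every edge has degree at most $D$, that every link has girth at least $g$, and that every path
with at most $g$ vertices in a link visits at most $s$ heavy edges of $X$. Then there are an
affine isometric action of $\Gamma$ on a Hilbert space, an equivariant map $\phi$ from the
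vertices of $X$ to that space, and a $c>0$ such that
$$\|\phi(x)-\phi(y)\|^2\geq c\operatorname{dist}(x,y)\qquad\text{for all vertices }x,y.$$
In particular $\Gamma$ has the Haagerup property.
\end{theorem}

Kazhdan groups acting on complexes with links of arbitrarily large girth were built from
Ramanujan graphs in \cite{BS}, and by Lubotzky, Manning and Wilton \cite{LMW} for degrees at
least $18$. Some hypothesis on girth is needed in Theorem \ref{main}: there are
$\tilde A_2$--buildings of degree $3$, and Caprace, Conder, Kaluba and Witzel \cite{CCKW} found
hyperbolic Kazhdan groups acting on complexes of degree $5$. In the other direction, the usual
way to disprove property (T) for groups of this kind is to construct walls, as in
\cite{OW} and \cite{Ash}. We do not use walls, and we know of no earlier result that rules out
property (T) in the whole range of degrees where the criterion is unavailable. The picture is
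different in Gromov's density model, where \.Zuk's argument \cite{Zuk2} starts at density $1/3$
but the true threshold is $1/4$ (see Oppenheim \cite{Opp}).

\subsection{Applications to random topology}

We use \.Zuk's criterion in the following form \cite{Zuk1}, \cite{BS}. Weights let us count
repeated triangles with multiplicity.

\begin{theorem}[\.Zuk's criterion]\label{zuk}
Let $\Gamma$ act properly and cocompactly on a simply connected pure 2--complex whose
triangles carry invariant positive weights. If every link is connected, and its weighted
random walk has second largest eigenvalue less than $1/2$, then $\Gamma$ has property (T).
\end{theorem}

A Steiner triple system on $[n]$ is a set of triangles covering each edge of $K_n$ exactly
once. Unions of $d$ independent random systems are the bounded--degree counterparts of
Linial--Meshulam complexes; see Lubotzky, Luria and Rosenthal \cite{LLR}. We call a random
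system \emph{spread} if its law is invariant under permutations of $[n]$ and, for each fixed
$k$, any $k$ given triangles all belong to it with probability at most $n^{-k+o(1)}$. For
example, the binomial random 3--uniform hypergraph of a suitable density $n^{-1+o(1)}$ contains
a Steiner triple system with high probability when $n\equiv1,3\pmod 6$ \cite{SSS}. Choosing
one of those it contains uniformly at random gives a spread system.

\begin{theorem}\label{steiner}
Fix $d\geq2$, and let $\mathcal X$ be the union of $d$ independent spread Steiner triple
systems on $[n]$. If $d\geq15$, then with high probability $\pi_1(\mathcal X)$ has property (T).
If $d\leq14$, then with high probability $\pi_1(\mathcal X)$ has an infinite quotient with the
Haagerup property, and so does not have property (T).
\end{theorem}

The first half follows quickly from Friedman's theorem. The second half is the new one.

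Now let $\mathcal T_{n,2}$ be the determinantal 2--tree, which is a $\mathbb Q$--acyclic complex
$T$ with complete 1--skeleton on $[n]$, chosen with probability proportional to
$|H_1(T;\mathbb Z)|^2$ \cite{Kal}, \cite{Lyo}. M\'esz\'aros \cite{Mes} showed that a union of
boundedly many copies is a coboundary expander. We remove the logarithm from the theorem of
\cite{VW} as well.

\begin{theorem}\label{trees}
There is an absolute constant $m_0$ such that, for each fixed $m\geq m_0$, the fundamental
group of a union of $m$ independent copies of $\mathcal T_{n,2}$ has property (T) with high
probability.
\end{theorem}

We do not determine the least such $m_0$. The union has mean degree about $3m$, but a positive
proportion of its edges are heavy, so Theorem \ref{robust} does not apply to it.

\subsection{Outline}

We construct an invariant inner product on edge vectors for which every triangle is
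equilateral. Section 2 defines it as a sum, over galleries of triangles, of products of
$2\times2$ matrices. Such products go back to Haagerup's positive definite functions on free
groups \cite{Haa} and their matrix versions \cite{KuS}. Here they must be corrected so that a
gallery which turns too far around a vertex gets weight exactly zero. Section 3 shows that the
correction can be made small, and this is where the number $14$ enters. Section 4 proves
positivity by a continuity argument. It rests on an identity of Ihara--Bass type \cite{Bas}, in
the spirit of Watanabe and Fukumizu \cite{WF}. Section 5 treats the random complexes and the
second half of Theorem \ref{main}.

\section{Galleries and fans}

In Sections 2--4, $X$ is as in Theorem \ref{robust}. The link of a vertex $x$ is the graph whose
vertices are the edges of $X$ at $x$ and whose edges are the triangles at $x$.

A \emph{gallery} of length $|\gamma|=k\geq0$ is a sequence
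$\gamma=(\sigma_0,e_1,\sigma_1,\dots,e_k,\sigma_k)$ in which $\sigma_{i-1}\neq\sigma_i$ are
triangles containing the edge $e_i$, and $e_i\neq e_{i+1}$. We refer to the $k$ steps as
\emph{crossings}. If $k\geq1$ and every $e_i$ contains $x$, we call $\gamma$ a \emph{fan at}
$x$. Fans at $x$ correspond to non--backtracking walks in the link of $x$. A single crossing is
a fan at both ends of its edge, while a longer fan has a unique center.

\subsection{Geometry}

Assume $g\geq7$, and make each triangle a hyperbolic equilateral triangle with angles
$2\pi/g$. Every cycle in a link then has length at least $2\pi$, so $X$ is a CAT($-1$) space
\cite[II.5]{BH}.

\begin{lemma}\label{geom}
Suppose that $g>2\ell+2$ and that the gallery $\gamma$ contains no fan of length greater than
$\ell$. Then the triangles of $\gamma$ are distinct, and each of them meets the geodesic joining
the barycenters of $\sigma_0$ and $\sigma_k$.
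\end{lemma}

\begin{proof}
Glue abstract copies of $\sigma_0,\dots,\sigma_k$ along $e_1,\dots,e_k$ to get a polygon $P$.
Each vertex of $P$ lies in at most $\ell+1$ triangles, so its angle is less than $\pi$. Hence
$P$ is a convex hyperbolic polygon. The natural map $P\to X$ is a local isometry. Indeed, the
link of a vertex of $P$ maps to a non--backtracking path of length less than $\pi$ in a graph
with no cycle shorter than $2\pi$, and the claim is clear at other points. Local geodesics in a
CAT(0) space are geodesics, so the map is an isometric embedding. Finally, the segment of $P$
joining the two barycenters crosses every $e_i$.
\end{proof}

\subsection{Weights}

For each triangle $\sigma$, let $H_\sigma$ be a Euclidean plane in which $\sigma$ is drawn as an
equilateral triangle of side $1$. An oriented edge $e=xy$ of $\sigma$ gives a unit vector
$v_e=v_{xy}=y-x\in H_\sigma$. Let $w_{\sigma,e}$ be the unit normal to $e$ pointing into
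$\sigma$. Put
$$\alpha=\frac{3}{40}.$$
We will use two properties of this number:
\begin{equation}\label{alpha}
13\alpha=1-\tfrac1{40}\qquad\text{and}\qquad(1+\alpha)^2<16\alpha .
\end{equation}
Let $a_e=0$ if $e$ is heavy, and $a_e=-\alpha$ otherwise. To a crossing $(\sigma,e,\sigma')$ we
attach the linear map $H_\sigma\to H_{\sigma'}$ given by
$$v_e\mapsto v_e,\qquad w_{\sigma,e}\mapsto a_e\,w_{\sigma',e}.$$
Let $A(\gamma):H_{\sigma_0}\to H_{\sigma_k}$ be the composition of these maps along $\gamma$.

Fix a real polynomial $p(z)=\sum_jp_jz^j$ with $p_0=p_1=p_2=1$, to be chosen in Lemma
\ref{small}. Given $x\in e\subset\sigma$, the two edge vectors of $\sigma$ leaving $x$ form a
basis of $H_\sigma$. Let $Q_0$ be the projection onto the one along $e$, parallel to the other,
and let $Q_1=1-Q_0$. For a fan $\gamma$ at $x$ of length $k$, define
\begin{equation}\label{F}
F(\gamma)=\sum_{i,j\in\{0,1\}}p_{k-1+i+j}\,Q_j^*A(\gamma)Q_i ,
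\end{equation}
where $Q_i$ refers to $(\sigma_0,e_1)$ and $Q_j$ to $(\sigma_k,e_k)$. In words, the inner product
between two edges that are $l$ steps apart along the fan is multiplied by $p_l$. We have
$F(\gamma)=A(\gamma)$ when $k=1$, and $F(\gamma)=0$ when $k\geq\deg p+2$.

A \emph{cutting} of a gallery is a partition of its crossings into consecutive blocks
$\gamma_1,\dots,\gamma_r$, each of which is a fan. Define $S(\gamma)$ for fans, by induction on
length, through
\begin{equation}\label{S}
F(\gamma)=\sum_{\text{cuttings of }\gamma}S(\gamma_r)\cdots S(\gamma_1).
\end{equation}
Thus $S=A$ on single crossings. For an arbitrary gallery, define $W(\gamma)$ to be the right
side of (\ref{S}), with $W=1$ in length $0$. Write $\gamma^-$ for $\gamma$ with its first
crossing removed.

\begin{lemma}\label{weights}
The weights have the following properties.
\begin{enumerate}
\item[(a)] Reversing $\gamma$ replaces $F(\gamma)$, $S(\gamma)$ and $W(\gamma)$ by their adjoints.
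\item[(b)] $S(\gamma)v_{e_1}=0$ for every fan of length at least $2$. Consequently
$W(\gamma)v_{e_1}=W(\gamma^-)v_{e_1}$ for every gallery of positive length.
\item[(c)] $W(\gamma)=0$ if $\gamma$ contains a fan of length greater than $\deg p+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds for $A$, hence for $F$, and hence by induction for $S$ and $W$.

For (b), let $\gamma$ be a fan at $x$ of length $k\geq2$, and let $u$ be the vector of $e_1$
oriented away from $x$. Then $A(\gamma)u=A(\gamma^-)u$. At the start of $\gamma$ we have
$Q_0u=u$, and at the start of $\gamma^-$ we have $Q_1u=u$. So (\ref{F}) gives
$$F(\gamma)u=\sum_jp_{k-1+j}Q_j^*A(\gamma^-)u=F(\gamma^-)u.$$
Now apply (\ref{S}) to $u$. The cuttings whose first block is one crossing contribute
$F(\gamma^-)u$. By induction, those whose first block has length between $2$ and $k-1$
contribute nothing. Hence $S(\gamma)u=0$. The statement about $W$ follows, since only cuttings
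beginning with a single crossing contribute to $W(\gamma)v_{e_1}$.

For (c), let $\gamma'$ be a maximal fan in $\gamma$, of length at least $\deg p+4$. Two
consecutive crossings determine the center of a fan. So a block that is not contained in
$\gamma'$ can share with $\gamma'$ only its first or its last crossing. Group the cuttings of
$\gamma$ according to their blocks not contained in $\gamma'$. Within a group, the other blocks
run over all cuttings of a fixed subfan $\gamma''$ of length at least $\deg p+2$. The sum over
the group therefore has the factor $F(\gamma'')=0$.
\end{proof}

\section{Spectral estimates}

Let $Y$ be a finite set of triangles of $X$. All constants in this section depend only on $D$
and $s$. A \emph{flag} is a pair $(\sigma,e)$ with $e\subset\sigma\in Y$. Put
$$\F=\bigoplus_{(\sigma,e)}H_\sigma,$$
and let $\F_x$ be the sum over the flags with $x\in e$. If $\gamma$ is a gallery in $Y$ of
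positive length, we regard a map $H_{\sigma_0}\to H_{\sigma_k}$ as an operator on $\F$ taking the
summand $(\sigma_0,e_1)$ to the summand $(\sigma_k,e_k)$. Let $E$ be the sum of $A(\gamma)$ over
all single crossings in $Y$, and let $E_x$ be its restriction to $\F_x$. Let $T_x$ be the
involution of $\F_x$ that exchanges, in each triangle, the two flags at $x$. Put $N_x=T_xE_x$.
Then $E_xN_x^{k-1}$ is the sum of $A(\gamma)$ over the fans at $x$ of length $k$.

The series $\sum_kN_x^k$ diverges in general, because the number of fans grows too quickly. We
will show that it can nevertheless be continued analytically. Call an operator $N$
\emph{$C$--tame} if $\|N\|\leq C$ and $\|(1-tN)^{-1}\|\leq C$ for all $t\in[0,1]$. In that case
$tN$ is also $C$--tame for each $t\in[0,1]$.

\begin{lemma}\label{runge}
For all $C$ and $\varepsilon>0$ there is a real polynomial $r$ such that
$\|r(N)-(1-N)^{-1}\|\leq\varepsilon$ for every $C$--tame operator $N$.
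\end{lemma}

\begin{proof}
This is Runge's pole--pushing argument. Take an integer $m\geq2C^2$ and put
$R_j=(1-jN/m)^{-1}$ for $0\leq j\leq m$. Then $\|NR_j/m\|\leq1/2$ and
$R_{j+1}=\sum_{k\geq0}(NR_j/m)^kR_j$. So if $R_j$ can be approximated to any accuracy by
polynomials in $N$ that depend only on $C$ and the accuracy, then so can $R_{j+1}$. Start from
$R_0=1$.
\end{proof}

\begin{lemma}\label{tame}
There is a constant $C$ such that, if $g$ is large enough, every $N_x$ is $C$--tame.
\end{lemma}

\begin{proof}
Write $N_x=N_0+V$, where $V$ collects the crossings of heavy edges. Then $\|V\|\leq D$. We first
treat $N_0$.

In the summand $(\sigma,e)$ of $\F_x$, use the orthonormal basis $(u_e,-w_{\sigma,e})$, where
$u_e$ is the vector of $e$ leaving $x$. Crossing a non--heavy edge $e$ into $\sigma'$ sends this
basis to $(u_e,\alpha w_{\sigma',e})$. The basis at the other flag of $\sigma'$ is
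$(u_e,w_{\sigma',e})$ rotated by $\pi/3$. Hence
$$N_0=B\otimes\begin{pmatrix}1/2&\sqrt3\alpha/2\\-\sqrt3/2&\alpha/2\end{pmatrix}.$$
Here $B$ is the non--backtracking matrix of the graph $G$ obtained from the link of $x$ in $Y$ by
splitting each heavy vertex into leaves. The degrees of $G$ are at most $14$. The $2\times2$
matrix has trace $(1+\alpha)/2$ and determinant $\alpha$. By (\ref{alpha}), its eigenvalues
$\mu,\bar\mu$ are not real, and $13|\mu|^2=39/40$. After diagonalizing it, we need only bound
$(1-zB)^{-1}$ for $z=t\mu$ and $z=t\bar\mu$, with $0<t\leq1$.

Let $\mathsf o$ and $\mathsf t$ send a directed edge of $G$ to its origin and its terminus, and
let $\mathsf r$ reverse directed edges. Then $B=\mathsf o^*\mathsf t-\mathsf r$. Let $\mathsf A$
and $\mathsf D$ be the adjacency and degree matrices of $G$. The Woodbury identity gives
$$(1-zB)^{-1}=(1+z\mathsf r)^{-1}+z(1-z^2)(1+z\mathsf r)^{-1}\mathsf o^*L(z)^{-1}\mathsf t(1+z\mathsf r)^{-1},
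\qquad L(z)=1-z\mathsf A+z^2(\mathsf D-1).$$
We bound $L(z)^{-1}$ as in Kotani and Sunada \cite{KS}. For a unit vector $f$ we have
$\ip{f}{L(z)f}=1-zb+z^2q$, with $b$ real and $q\leq13$. Therefore
$$|\ip f{L(z)f}|\geq|z|\,\big|\operatorname{Im}(z^{-1}+zq)\big|
=|\sin\arg\mu|\,(1-q|z|^2)\geq\tfrac1{40}|\sin\arg\mu| .$$
So $N_0$ is $C_0$--tame for an absolute constant $C_0$.

Now put $R=(1-tN_0)^{-1}$, so that $1-tN_x=(1-tN_0)(1-tRV)$. Choose $r$ by Lemma \ref{runge} for
$C_0$ and a small $\varepsilon$. Each term of $(r(tN_0)V)^{s+1}$ comes from a non--backtracking
walk in the link with at most $(s+1)(\deg r+1)$ crossings, of which $s+1$ are heavy. If $g$ is
large there is no such walk, so this operator is zero. If $\varepsilon$ is small in terms of
$C_0$, $D$ and $s$, it follows that $\|(tRV)^{s+1}\|\leq1/2$. Hence
$\|(1-tRV)^{-1}\|\leq2\sum_{j\leq s}(C_0D)^j$.
\end{proof}

Consider the formal power series
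$$\Sigma_x(t)=\sum_{\substack{\gamma\text{ a fan at }x\text{ in }Y\\|\gamma|\geq2}}t^{|\gamma|}S(\gamma).$$

\begin{lemma}\label{small}
The polynomial $p$ can be chosen so that, for all $Y$ and $x$, the series $\Sigma_x$ is a
rational function with no pole in $[0,1]$, and $\|\Sigma_x(t)\|\leq1/160$ for $t\in[0,1]$.
\end{lemma}

\begin{proof}
Let $C$ be given by Lemma \ref{tame}, let $r$ be given by Lemma \ref{runge} for a small
$\varepsilon$, and put $p(z)=1+z+z^2+z^3r(z)$. For $h\in\{0,1,2\}$ and any $C$--tame $N$,
\begin{equation}\label{shift}
\sum_{l\geq0}p_{l+h}N^l-(1-N)^{-1}=N^{3-h}\big(r(N)-(1-N)^{-1}\big).
\end{equation}
Let $G_0(t)=tE_x(1-tN_x)^{-1}$, and let $G_1(t)=\sum_\gamma t^{|\gamma|}F(\gamma)$, summed over all
fans at $x$ in $Y$. By (\ref{F}),
$$G_1(t)=\sum_{i,j}Q_j^*\,tE_x\Big(\sum_lp_{l+i+j}(tN_x)^l\Big)Q_i ,$$
where $Q_0$ and $Q_1$ act on each summand of $\F_x$. Since $Q_0+Q_1=1$, identity (\ref{shift})
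shows that $\|G_1(t)-G_0(t)\|\leq C'\varepsilon$ on $[0,1]$, for a constant $C'$.

Put $S_x=tE_x+\Sigma_x$. Relation (\ref{S}) says that $G_1=S_x+S_xT_xG_1$ as formal series. Thus
$$S_x=G_1(1+T_xG_1)^{-1},\qquad\text{while}\qquad tE_x=G_0(1+T_xG_0)^{-1}.$$
On $[0,1]$, both $G_0$ and $(1+T_xG_0)^{-1}=1-tN_x$ are bounded by constants. So for small
$\varepsilon$ the operator $1+T_xG_1$ is invertible there, and $\|S_x-tE_x\|\leq1/160$.
\end{proof}

We now fix this $p$, and take $g$ large enough for Lemma \ref{tame} and for Lemma \ref{geom} with
$\ell=\deg p+3$.

\section{The invariant inner product}

For triangles $\sigma,\tau$ of $X$, let $K(\tau,\sigma):H_\sigma\to H_\tau$ be the sum of
$W(\gamma)$ over all galleries from $\sigma$ to $\tau$. By Lemma \ref{weights}(c), every gallery
of nonzero weight satisfies the hypothesis of Lemma \ref{geom}. The sum is therefore finite. By
Lemma \ref{weights}(a), $K$ defines a symmetric bilinear form on the algebraic direct sum
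$\bigoplus_\sigma H_\sigma$. This form is $\Gamma$--invariant.

For a finite set $Y$ of triangles, let
$$K_Y(t)=\sum_{\gamma\text{ in }Y}t^{|\gamma|}W(\gamma),$$
a self--adjoint operator on $H_Y=\bigoplus_{\sigma\in Y}H_\sigma$. The triangles of a gallery of
nonzero weight are distinct, so $K_Y(t)$ is a \emph{polynomial} in $t$. Let $\iota:H_Y\to\F$ copy
a vector of $H_\sigma$ to the three flags of $\sigma$, and put
$$M(t)=tE+\sum_x\Sigma_x(t).$$

\begin{lemma}\label{pos}
For $0\leq t<1$, the operators $1+M(t)$ and $K_Y(t)$ are positive definite, and
\begin{equation}\label{inverse}
K_Y(t)^{-1}=\iota^*(1+M(t))^{-1}\iota-2 .
\end{equation}
\end{lemma}

\begin{proof}
Split $\F=\F^v\oplus\F^w$ into the spans of the vectors $v_e$ and of the vectors $w_{\sigma,e}$.
By Lemma \ref{weights}(a) and (b), every coefficient of $\Sigma_x$ is self--adjoint and vanishes
on $\F^v$. Hence the same is true of $\Sigma_x(t)$ for all $t\in[0,1]$, and $M(t)$ preserves the
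splitting. Suppose that the edge $e$ lies in $d$ triangles of $Y$.

On the part of $\F^v$ belonging to $e$, the operator $1+M(t)$ has eigenvalue $1+t(d-1)$ on
constant vectors and eigenvalue $1-t$ on their complement. On the part of $\F^w$ belonging to
$e$, the eigenvalues of $1+tE$ are among $1-ta_e$ and $1+ta_e(d-1)$. Both are at least $1/40$ by
(\ref{alpha}). Each flag belongs to two of the spaces $\F_x$, so
$\|\sum_x\Sigma_x(t)\|\leq1/80$ by Lemma \ref{small}. Thus
\begin{equation}\label{w}
1+M(t)\geq\tfrac1{80}\qquad\text{on }\F^w,
\end{equation}
and $1+M(t)$ is positive definite for $t<1$.

The operator $T=\iota\iota^*-1$ passes from a flag to the two other flags of its triangle. As a
formal series, $M$ is the sum of $t^{|\gamma|}S(\gamma)$ over all fans in $Y$. So by the
definition of $W$,
$$K_Y=1+\iota^*(M+MTM+MTMTM+\cdots)\iota=1+\iota^*M(1-TM)^{-1}\iota .$$
Put $U=M(1+M)^{-1}$. Then $1-TM=(1-\iota\iota^*U)(1+M)$, and so
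$$K_Y=1+\iota^*U(1-\iota\iota^*U)^{-1}\iota=(1-\iota^*U\iota)^{-1}.$$
Since $\iota^*\iota=3$, the operator $1-\iota^*U\iota$ is the right side of (\ref{inverse}). This
is a rational function with no pole in $[0,1)$. Its product with the polynomial $K_Y(t)$ is $1$
as a formal series, and hence at every point of $[0,1)$. So $K_Y(t)$ is invertible on $[0,1)$. It
is also self--adjoint and continuous, and $K_Y(0)=1$. It is therefore positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
On any finitely supported vector, the form $K$ agrees with $K_Y(1)$ once $Y$ is large enough. By
Lemma \ref{pos}, $K$ is positive semidefinite. Let $\mathcal H$ be the Hilbert space it defines,
which carries an orthogonal representation of $\Gamma$.

Let $e$ be an oriented edge of $\sigma$, and consider $v_e\in H_\sigma$. We apply Lemma
\ref{weights}(b) to the galleries from $\sigma$ that begin by crossing $e$. This gives, for every
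triangle $\tau$,
$$K(\tau,\sigma)v_e=\sum_{\sigma'\supset e}\ \sum_{\gamma}W(\gamma)v_e ,$$
where $\gamma$ runs over the galleries from $\sigma'$ to $\tau$ that do not begin by crossing $e$.
The right side does not depend on $\sigma$. So the class $b(e)\in\mathcal H$ of $v_e$ does not
depend on $\sigma$ either. In each triangle $xyz$ we have $b(xy)+b(yz)+b(zx)=0$. Since $X$ is
simply connected, there is a map $\phi$ with $b(xy)=\phi(y)-\phi(x)$. Since $b$ is equivariant,
$\phi$ is equivariant for an affine isometric action of $\Gamma$ on $\mathcal H$.

It remains to prove the lower bound. Let $x\neq y$ be vertices at graph distance $k$. Choose an
edge path from $x$ to $y$ inside the union of the triangles that meet the geodesic $[x,y]$. Choose
one such triangle for each edge of the path, and let $\xi$ be the sum of the corresponding vectors
$v_e$. Let $\Delta$ be the diameter of a triangle, and let $Y$ consist of the triangles contained
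in the closed $2\Delta$--neighborhood of $[x,y]$. Neighborhoods of geodesics are convex, so by
Lemma \ref{geom} the set $Y$ contains every gallery of nonzero weight between two chosen
triangles. Hence
$$\|\phi(y)-\phi(x)\|^2=\ip\xi{K_Y(1)\xi}.$$
Moreover $|Y|\leq C_Xk$, because the action is proper and cocompact.

Let $\eta\in H_Y$ be the gradient, in each plane $H_\sigma$, of the affine extension of the graph
distance from $x$. Then $\ip\xi\eta=k$ and $\|\iota\eta\|^2\leq4|Y|$. The $\F^v$--component of
$\iota\eta$ is constant at each edge, and $1+M(t)\geq1$ on such vectors. So (\ref{inverse}) and
(\ref{w}) give $\ip\eta{K_Y(t)^{-1}\eta}\leq320|Y|$. By the Cauchy--Schwarz inequality,
$$k^2\leq\ip\xi{K_Y(t)\xi}\,\ip\eta{K_Y(t)^{-1}\eta}\leq320\,C_Xk\,\ip\xi{K_Y(t)\xi}.$$
Letting $t\to1$ completes the proof.
\end{proof}

\section{Random complexes}

Some complexes below are glued from triangles without being simplicial. If the links of such a
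complex have girth at least $7$, then its universal cover is CAT($-1$) as in Section 2.1, and is
simplicial by the uniqueness of geodesics. If also every edge has degree at least $2$, then the
universal cover is infinite. Indeed, a gallery turning alternately left and right can be continued
forever, and its triangles are distinct by Lemma \ref{geom}.

The \emph{incidence graph} of a complex has a node for each edge and each triangle, and joins each
triangle to its three edges. A non--backtracking walk in a link gives a non--backtracking walk in
the incidence graph.

\subsection{Degree fifteen}

\begin{proof}[Proof of the second half of Theorem \ref{main}]
Take $15k$ triangles with sides numbered $1,2,3$. For each $i$, independently and uniformly
partition the triangles into blocks of size $15$, and glue together the $i$th sides within each
block, respecting the numbering of the corners. The resulting complex has three vertices. Each
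link is a random $15$--regular bipartite graph from the configuration model. The incidence graph
is also a configuration model. By the usual Poisson approximation for short cycles \cite{Wor},
with probability bounded away from $0$ as $k\to\infty$ it has no cycle of length at most
$2\max(g,7)$.

A uniformly random simple $15$--regular bipartite graph has second adjacency eigenvalue at most
$2\sqrt{14}+o(1)$ with high probability \cite{BDH}, and $2\sqrt{14}<15/2$. So for large $k$ there
is an outcome in which all three links have girth at least $\max(g,7)$ and satisfy Theorem
\ref{zuk}. Its fundamental group is infinite and has property (T).
\end{proof}

\subsection{Steiner unions}

We count a triangle once for each system containing it. This does not change the fundamental
group, and it makes every degree equal to $d$.

\begin{proof}[Proof of Theorem \ref{steiner}]
By permutation invariance, each link is a union of $d$ independent uniformly random perfect
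matchings on $n-1$ points. Friedman's theorem \cite{Fri} states that, for fixed $\varepsilon>0$,
the second adjacency eigenvalue of this graph exceeds $2\sqrt{d-1}+\varepsilon$ with probability
$O(n^{-\tau})$, where $\tau=\lceil\sqrt{d-1}\,\rceil-1$. For $d\geq15$ we have $\tau\geq3$ and
$2\sqrt{d-1}<d/2$. A union bound over the $n$ links and Theorem \ref{zuk} give property (T).

Now let $d\leq14$. The links have some short cycles, which we will remove by contracting edges.
Let $g\geq7$ be given by Theorem \ref{robust} for $D=10^4$ and $s=10^3$. Put $L=10^4g$, and let
$I$ be the incidence graph of $\mathcal X$.

\emph{Step 1. With high probability, every connected subgraph of $I$ with at most $100L$ nodes has
cycle rank at most $4$.} Add to such a subgraph all edges of its $k$ triangles. Then build it from
one edge by attaching the triangles one at a time along existing edges. A triangle that brings a
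new vertex of $[n]$ creates no cycle, and any other triangle creates at most two independent
cycles. If the rank is at least $5$, the triangles therefore span at most $k-1$ vertices. Since the
systems are spread, the expected number of such configurations is $n^{-1+o(1)}$. From now on we
assume that there are none.

\emph{Step 2. The edges to be contracted.} Let $Z_0$ be a minimal set of edges that meets every
cycle of $I$ of length at most $L$. Each member of $Z_0$ lies on such a cycle containing no other
member, and these cycles are independent. By Step 1, a connected subgraph of $I$ with at most $50L$
nodes contains at most $4$ members of $Z_0$.

Starting from $Z_0$, repeatedly add the third edge of any triangle that has exactly two edges in
the current set. Let $Z$ be the final set. Consider the subgraph of $I$ formed by the current set
and the triangles used so far. A component with $j$ members of $Z_0$ and $t$ triangles has $j+t$
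edges and cycle rank $t-j+1$. If it has at most $50L$ nodes, then $j\leq4$ and the rank is at most
$4$, so $t\leq7$. Each step merges at most two components, so by induction these bounds hold
throughout. Every component thus contains at most $11$ members of $Z$.

Call a triangle \emph{thin} if exactly one of its edges is in $Z$. A connected subgraph of $I$ with
at most $L$ nodes can touch at most $4$ of the above components. It therefore contains at most
$4\cdot11\cdot14=616$ thin triangles.

\emph{Step 3. The contraction.} Contract each edge of $Z$ to a point, contract each triangle with
three edges in $Z$ to a point, and flatten each thin triangle by identifying its two other edges.
Call the result $\mathcal X'$. Every edge loop in $\mathcal X'$ lifts to an edge loop in
$\mathcal X$ after inserting edges of $Z$. So $\pi_1(\mathcal X')$ is a quotient of
$\pi_1(\mathcal X)$.

The edges of $\mathcal X'$ correspond to the components of the subgraph of $I$ formed by the thin
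triangles and the edges outside $Z$. By Step 2, each component has at most $616$ thin triangles.
It is a tree, because every cycle of length at most $L$ meets $Z$. A component with $k$ edges gives
an edge of $\mathcal X'$ of degree $kd-2(k-1)$, which lies between $2$ and $10^4$. This edge can be
heavy only if the component contains a thin triangle.

A path with at most $g$ vertices in a link of $\mathcal X'$ comes from a connected subgraph of $I$
with at most $L$ nodes, so it visits at most $616$ heavy edges. In the same way, a link cycle of
length less than $g$ would give a cycle of $I$ of length at most $L$ that avoids $Z$, and there is
none. So Theorem \ref{robust} applies to the universal cover of $\mathcal X'$. Hence
$\pi_1(\mathcal X')$ has the Haagerup property, and it is infinite by the remark opening this
section. Property (T) passes to quotients, so $\pi_1(\mathcal X)$ does not have it.
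\end{proof}

\subsection{Hypertree unions}

Each triangle belongs to $\mathcal T_{n,2}$ with probability $3/n$, and each edge lies in at least
one of its triangles. Since the measure is determinantal, the number of its triangles in any fixed
set is distributed as a sum of independent Bernoulli variables \cite{HKPV}. So Chernoff bounds
apply to these counts.

\begin{proof}[Proof of Theorem \ref{trees}]
Count triangles with multiplicity. Fix a vertex, and let $\mathsf A$ be the adjacency matrix of its
link, with degrees $d_u\geq m$. Let $\mathsf J$ be the all--ones matrix, and put $\delta=1/100$. For
$m$ large, the following two statements hold with probability $1-o(1/n)$.
\begin{enumerate}
\item[(i)] Every set of $k\leq n/2000$ link vertices spans at most $\delta mk$ edges.
\item[(ii)] $|y^t(\mathsf A-\frac{3m}n\mathsf J)z|\leq C\sqrt m\,n$ for all vectors $y,z$ with
entries in $[-1,1]$, where $C$ is an absolute constant.
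\end{enumerate}
Indeed, the probability that (i) fails is at most
$$\sum_{k\leq n/2000}\Big[\frac{en}k\Big(\frac{500k}n\Big)^{\delta m}\Big]^k=o(1/n).$$
For (ii) it suffices to control the number of edges inside one set, or between two disjoint sets.
Each such count has mean at most $2mn$. It deviates from its mean by $C'\sqrt m\,n$ with
probability at most $5^{-n}$ when $C'$ is large, and there are at most $4^n$ counts.

Assume (i) and (ii). Let $x$ be an eigenvector of the random walk with eigenvalue $\lambda$,
satisfying $\sum d_ux_u=0$ and $\sum d_ux_u^2=mn$. Since
$$\int_0^\infty\sum_{u:|x_u|>\theta}d_u|x_u|\,d\theta=mn,$$
there is a $\theta\in[45,45e^{100}]$ such that the set $P=\{u:|x_u|>\theta\}$ satisfies
$\theta\sum_{u\in P}d_u|x_u|\leq\delta mn$. Write $x=y+z$ with $y=x\one_P$. We have
$\sum x_u^2\leq n$, so $|P|\leq n/2000$. By (i) and Hall's theorem, the edges inside $P$ can be
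oriented with all out--degrees at most $\lceil\delta m\rceil\leq2\delta m$. Hence
$$y^t\mathsf Ay\leq2\Big(\sum_{u\to v}y_u^2\Big)^{1/2}\Big(\sum_{u\to v}y_v^2\Big)^{1/2}
\leq2\sqrt{2\delta}\,mn .$$
By the choice of $\theta$, we have $|y^t\mathsf Az|\leq\delta mn$ and
$|\one^t\mathsf Az|=|\sum d_uy_u|\leq\delta mn$. The second bound and (ii) give
$|\sum z_u|\leq\delta n+O(n/\sqrt m)$. Using (ii) again,
$z^t\mathsf Az\leq(3\delta^2+O(m^{-1/2}))mn$. Altogether,
$$\lambda=\frac{x^t\mathsf Ax}{mn}\leq2\sqrt{2\delta}+2\delta+3\delta^2+O(m^{-1/2})<\frac12$$
for $m$ large. In particular the link is connected. A union bound over the $n$ links and Theorem
\ref{zuk} finish the proof.
\end{proof}

\begin{thebibliography}{CCKW22}

\bibitem[Ash21]{Ash} C. J. Ashcroft, Link conditions for the Haagerup property, preprint, 2021.

\bibitem[Bas92]{Bas} H. Bass, The Ihara--Selberg zeta function of a tree lattice,
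\emph{Internat. J. Math.} 3 (1992).

\bibitem[BDH22]{BDH} G. Brito, I. Dumitriu and K. D. Harris, Spectral gap in random bipartite
biregular graphs and applications, \emph{Combin. Probab. Comput.} 31 (2022).

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature},
Springer, 1999.

\bibitem[B\'S97]{BS} W. Ballmann and J. \'Swi\k{a}tkowski, On $L^2$-cohomology and property (T) for
automorphism groups of polyhedral cell complexes, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem[CCKW22]{CCKW} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel, Hyperbolic generalized
triangle groups, property (T) and finite simple quotients, \emph{J. Lond. Math. Soc.} 106 (2022).

\bibitem[Fri08]{Fri} J. Friedman, A proof of Alon's second eigenvalue conjecture and related
problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).

\bibitem[Gar73]{Gar} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of
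$p$-adic groups, \emph{Ann. of Math.} 97 (1973).

\bibitem[Haa79]{Haa} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric
approximation property, \emph{Invent. Math.} 50 (1979).

\bibitem[HKP21]{HKP} C. Hoffman, M. Kahle and E. Paquette, Spectral gaps of random graphs and
applications, \emph{Int. Math. Res. Not.} (2021).

\bibitem[HKPV06]{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Determinantal processes
and independence, \emph{Probab. Surv.} 3 (2006).

\bibitem[Kal83]{Kal} G. Kalai, Enumeration of $\mathbb Q$-acyclic simplicial complexes,
\emph{Israel J. Math.} 45 (1983).

\bibitem[KS00]{KS} M. Kotani and T. Sunada, Zeta functions of finite graphs,
\emph{J. Math. Sci. Univ. Tokyo} 7 (2000).

\bibitem[KS04]{KuS} M. G. Kuhn and T. Steger, Free group representations from vector-valued
multiplicative functions, I, \emph{Israel J. Math.} 144 (2004).

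\bibitem[LLR19]{LLR} A. Lubotzky, Z. Luria and R. Rosenthal, Random Steiner systems and bounded
degree coboundary expanders of every dimension, \emph{Discrete Comput. Geom.} 62 (2019).

\bibitem[LMW19]{LMW} A. Lubotzky, J. F. Manning and H. Wilton, Generalized triangle groups,
expanders, and a question of Agol and Wise, \emph{Comment. Math. Helv.} 94 (2019).

\bibitem[Lyo03]{Lyo} R. Lyons, Determinantal probability measures,
\emph{Publ. Math. IH\'ES} 98 (2003).

\bibitem[M\'es23]{Mes} A. M\'esz\'aros, Coboundary expansion for the union of determinantal
hypertrees, arXiv:2311.17897.

\bibitem[Opp26]{Opp} I. Oppenheim, The property (T) threshold for random groups and Banach fixed
point properties, arXiv:2609.21255.

\bibitem[OW11]{OW} Y. Ollivier and D. T. Wise, Cubulating random groups at density less than $1/6$,
\emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[SSS23]{SSS} A. Sah, M. Sawhney and M. Simkin, Threshold for Steiner triple systems,
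\emph{Geom. Funct. Anal.} 33 (2023).

\bibitem[Van22]{VW} A. Vander Werf, Simplex links in determinantal hypertrees, arXiv preprint, 2022.

\bibitem[WF09]{WF} Y. Watanabe and K. Fukumizu, Graph zeta function in the Bethe free energy and
loopy belief propagation, \emph{Adv. Neural Inf. Process. Syst.} 22 (2009).

\bibitem[Wor99]{Wor} N. C. Wormald, Models of random regular graphs, in \emph{Surveys in
Combinatorics 1999}, Cambridge University Press.

\bibitem[\.Zuk96]{Zuk1} A. \.Zuk, La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les
poly\`edres, \emph{C. R. Acad. Sci. Paris S\'er. I} 323 (1996).

\bibitem[\.Zuk03]{Zuk2} A. \.Zuk, Property (T) and Kazhdan constants for discrete groups,
\emph{Geom. Funct. Anal.} 13 (2003).

\end{thebibliography}
\end{document}
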